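\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\newcommand{\C}{\mathcal C}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathcal D}
\newcommand{\U}{\mathcal U}
\newcommand{\Sph}{\mathbb S}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{conv}[thm]{Convention}
\numberwithin{equation}{section}

\title[Semiconcavity of the null cut function]{Semiconcavity of the null cut function of a wavefront in a cone structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The null cut function $c$ gives the instant at which each trajectory of an anisotropic, time-dependent wave leaves the wavefront. Its optimal regularity is determined for any globally hyperbolic cone structure and a source of any codimension in a time slice. The function $c$ is locally bounded away from zero exactly when the source is $C^{1,1}$. Where finite, it is locally Lipschitz for $C^{2,1}$ sources and locally semiconcave for $C^{3,1}$ ones, focal points included. Particular cases include the semiconcavity of the cut time of every complete Riemannian or Finsler manifold, and the Lipschitz continuity and semiconcavity of the Lorentzian cut time up to the lightlike directions. The null cut locus has locally finite Hausdorff measure of codimension two.
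\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A wave whose velocity depends on the point, the direction and the time determines a cone structure $\C$ on $M=\R\times N$, $\dim N=n\ge2$. Its fronts are the slices of $\partial J^+(S_0)$, where $S_0=\{0\}\times S$ is the source. This description of Huygens' principle is due to Javaloyes, Pend\'as-Recondo and S\'anchez \cite{JPS}. Each cone geodesic orthogonal to $S_0$ stays on the front until an instant $c$, the \emph{null cut function}. The key result of that paper, \cite[Thm.~4.8]{JPS}, states that $c>\varepsilon>0$ for smooth compact $S$ (see also \cite{AlJ,JP}).

More is known in the time-independent case, where $c$ is the distance to the cut locus. It is locally Lipschitz, by Itoh and Tanaka \cite{IT} for Riemannian metrics and by Li and Nirenberg \cite{LN} for Finsler ones. Castelpietra and Rifford \cite{CR} showed that the \emph{focal} time is locally semiconcave. For the cut time, Figalli, Rifford and Villani \cite{FRV} obtained semiconcavity on surfaces under a convexity assumption on the tangent focal locus. To our knowledge, the general Riemannian case has remained open. For spacetimes, Metsch \cite{Me} recently proved that the cut time of a point is locally Lipschitz in timelike directions. His constant blows up at the light cone, and the case of a lightlike direction whose cut point is conjugate is left open there. Semiconcavity is obtained in \cite{Me} for timelike directions with non-conjugate cut point.

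The following results are proved here, with no assumption on focal points.
\begin{enumerate}
\item For any closed source, small values of $c$ are comparable to the radius of the largest tangent ball which misses the source, Thm.~\ref{t:reach}. In particular, \cite[Thm.~4.8]{JPS} holds for a compact $C^1$ submanifold if and only if it is $C^{1,1}$.

\item For any wind and codimension, $c$ is continuous if $S$ is $C^2$. Where it is finite, it is locally $C^{0,\alpha}$ if $S$ is $C^{2,\alpha}$, and \emph{locally semiconcave} if $S$ is $C^{3,1}$. The same holds jointly in any parameters of the source. This is the main result, Thm.~\ref{t:main}, and its exponents are optimal, \S\ref{s:opt}.

\item For $C^{2,1}$ sources, the null cut locus has locally finite $(n-1)$-dimensional measure, Cor.~\ref{c:size}. This also confirms an expectation of Li and Nirenberg on Hamilton-Jacobi equations which depend on the unknown, Cor.~\ref{c:LN}.

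\item The cut time of a complete Riemannian or Finsler manifold is locally semiconcave on the unit tangent bundle where it is finite. So, injectivity domains are always locally semiconvex, Cor.~\ref{c:riem}.

\item The cut time of a globally hyperbolic Lorentzian manifold is locally Lipschitz and semiconcave up to and including the light cone, Thm.~\ref{t:lor}.
\end{enumerate}

The method compares each ray with a competitor at a \emph{fixed coordinate displacement} $w$ from it. The time gained by the competitor, divided by $|w|^2$, is uniformly regular and uniformly increasing along the ray, also as $w\to0$. Thus, focal and non-focal cut points are treated at once. The model is the two-point function of Andrews \cite{An}, from which Brendle \cite{Br} deduced that the reciprocal of the inscribed radius of a Euclidean hypersurface is semiconvex. The monotonicity that we use is a two-point counterpart of the monotonicity of Hessians in \cite{CR}.

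In \S\ref{s:pre} we collect the causal background and study small past cones. The lower bound is proved in \S\ref{s:low}, and the main theorem in \S\ref{s:reg}. The cut locus, the arrival time and the time-independent case occupy \S\ref{s:app}. Lorentzian causal geodesics need one further argument, which is given in \S\ref{s:lor}.

\section{Preliminaries on cones and rays}\label{s:pre}

\subsection{Cone structures and causality}
We follow \cite{JS,JPS}. At each $q=(t,x)\in M$, the velocities of the wave form a smooth compact hypersurface $\Sigma_q\subset T_xN$ with positive principal curvatures, which depends smoothly on $q$. The cone $\C_q$ consists of the positive multiples of the vectors $(1,v)$, $v\in\Sigma_q$. The chronological and causal relations are denoted by $\ll$ and $\le$.

\begin{conv}\label{conv}
The slices $\{t=\mathrm{const}\}$ are Cauchy hypersurfaces, and causal curves are future-directed and parametrized by $t$. We also take $\partial_t$ timelike, that is, $\Sigma_q$ encloses the origin. This is no restriction for the study of $c$, which depends only on $\C$, $t$ and $S_0$. Indeed, as in \cite[\S6.2]{JPS}, one can split $M$ again along the flow of a timelike vector field on which $dt$ equals $1$.
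\end{conv}

We will use these standard facts (see \cite{AJ,JS,Mi}):
\begin{itemize}
\item[(C1)] The relation $\ll$ is open. Each of $q\le q'\ll q''$ and $q\ll q'\le q''$ implies $q\ll q''$.
\item[(C2)] If $q\ne q'$ and $q\not\ll q'$, any causal curve from $q$ to $q'$ is a cone geodesic.
\item[(C3)] The relation $\le$ is closed, and $J^-(K)\cap\{t\ge a\}$ is compact for compact $K$.
\end{itemize}

\subsection{Rays}
Put $H(q,p)=\max_{v\in\Sigma_q}p(v)$ for $p\in T_x^*N$. This function is positively one-homogeneous in $p$, and smooth and positive for $p\neq0$. The vector $H_p$ is the point of $\Sigma_q$ with outer conormal $p$, and $H_{pp}$ is positive semi-definite with kernel $\R p$.

Cone geodesics are the lightlike pregeodesics of any compatible Lorentz-Finsler metric \cite[Thm.~6.6]{JS}. By the Legendre transform, they are the curves $\hat\gamma(t)=(t,\gamma(t))$ with
\[
\dot\gamma=H_p(t,\gamma,p),\qquad \dot p=-H_x(t,\gamma,p),\qquad p\ne0 .
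\]
We call them \emph{rays}. They are defined for all $t$, and the covector $p(t)$ of a ray is determined up to a positive constant.

Euler's identities show that $p\cdot\delta\gamma$ is constant along any variation through rays. So, for a family of rays with endpoints $(t_0,x_0)$ and $(t_1,x_1)$,
\begin{equation}\label{e:cons}
p(t_1)\,dx_1-H|_{t_1}\,dt_1=p(t_0)\,dx_0-H|_{t_0}\,dt_0 .
\end{equation}
Moreover, in a chart and locally uniformly in $q$, there is $\kappa>0$ such that
\begin{equation}\label{e:exc}
H(q,\omega')-\omega'\big(H_p(q,\omega)\big)\ge\kappa|\omega'-\omega|^2,\qquad \omega,\omega'\in\Sph^{n-1}.
\end{equation}
Indeed, the left-hand side is positive for $\omega'\ne\omega$, and it has a non-degenerate zero minimum at $\omega'=\omega$.

\subsection{The departure function}
For $q\in M$ and $z\in N$, let
\[
\ell(q,z)=\sup\{t':(t',z)\le q\}\in[-\infty,t(q)] .
\]
By (C1) and (C3),
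\[
(t',z)\ll q\iff t'<\ell(q,z),\qquad (t',z)\le q\iff t'\le\ell(q,z).
\]
In particular, $\ell$ is continuous.

\begin{lemma}\label{l:ell}
Let $q_0\in M$ and fix a chart of $N$ around its projection. There are an open neighborhood $Q$ of $q_0$ and constants $\sigma_0,\kappa>0$, $C\ge1$ such that the following holds on the open set
\[
\U=\{(q,z):q\in Q,\ 0<t(q)-\ell(q,z)<\sigma_0\}.
\]
\begin{itemize}
\item[(i)] If $\hat\gamma$ is a ray, $q=\hat\gamma(t)\in Q$ and $0<\sigma<\sigma_0$, then $\ell(q,\gamma(t-\sigma))=t-\sigma$. For $(q,z)\in\U$, exactly one ray joins $(\ell(q,z),z)$ to $q$. Let $\omega(q,z)\in\Sph^{n-1}$ be its unit covector at $q$. Then $\ell$ and $\omega$ are smooth on $\U$, and $z\mapsto(\ell,\omega)$ is a local diffeomorphism.
\item[(ii)] $\partial_z\ell$ is a positive multiple of the covector of that ray at $z$.
\item[(iii)] If $\hat\gamma$ is any ray, with unit covector $\bar\omega$ at $q=\hat\gamma(t)$, and $(q,z)\in\U$, then
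\[
\frac{d}{dt}\,\ell(\hat\gamma(t),z)\ge\kappa\,|\omega(q,z)-\bar\omega|^2 .
\]
\item[(iv)] For $q\in Q$ and $0<\sigma<\sigma_0$, the set $O=\{\ell(q,\cdot)>t(q)-\sigma\}$ is a convex domain whose boundary has positive principal curvatures. If $z\in\partial O$ and $e=\partial_z\ell/|\partial_z\ell|$, then
\[
B(z+\sigma e/C,\ \sigma/C)\subset O\subset B(z+C\sigma e,\ C\sigma).
\]
\end{itemize}
\end{lemma}

\begin{proof}
Consider the ray with unit covector $\omega$ at $q=(t,x)$. Its position at time $t-\sigma$ can be written as
\[
\mathcal E(q,\sigma,\omega)=x-\sigma W(q,\sigma,\omega),
\]
where $W$ is smooth across $\sigma=0$ and $W(q,0,\omega)=H_p(q,\omega)$. As $\Sigma_q$ encloses the origin, the map $(\sigma,\omega)\mapsto(\sigma|W|,W/|W|)$ restricts to a diffeomorphism of $\{0\}\times\Sph^{n-1}$, and its differential is invertible there. Hence $\mathcal E(q,\cdot,\cdot)$ embeds $(0,\sigma_0)\times\Sph^{n-1}$ in $N\setminus\{x\}$, for small $\sigma_0$ and all $q$ near $q_0$.

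If $(q,z)\in\U$, then (C2) gives $z=\mathcal E(q,t-\ell,\omega')$ for some $\omega'$. Conversely, if $z=\mathcal E(q,\sigma,\omega)$ with $0<\sigma<\sigma_0$, then $t-\sigma\le\ell(q,z)<t$. So $(q,z)\in\U$, and injectivity gives $\ell=t-\sigma$. Thus $(t-\ell,\omega)$ is the inverse of $\mathcal E(q,\cdot,\cdot)$, which proves (i).

Let $p_0$ be the covector at $z$ of the solution with final covector $\omega=\omega(q,z)$. Put $h=H(\ell,z,p_0)$, which is positive and bounded. By \eqref{e:cons},
\[
h\,d\ell=p_0\,dz+H(q,\omega)\,dt-\omega\,dx .
\]
This gives (ii). Evaluating on the velocity $(1,H_p(q,\bar\omega))$, with $z$ fixed, and using \eqref{e:exc} gives (iii).

Finally, $O$ is the domain bounded by $x-\sigma W(q,\sigma,\Sph^{n-1})$, and $W(q,\sigma,\cdot)$ is $C^2$-close to a parametrization of $\Sigma_q$. So, the principal radii of $\partial O$ lie in $[\sigma/C,C\sigma]$, and (iv) follows from Blaschke's rolling theorem.
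\end{proof}

\section{General setting and minimization for small times}\label{s:low}

Let $S\subset N$ be closed and non-empty, and $S_0=\{0\}\times S$. For $s\in S$ and a covector direction $\xi=(s,[p])$, let $\hat\gamma_\xi$ be the ray with these data at $t=0$.

\begin{defi}
The \emph{null cut function} is
\[
c(\xi)=\sup\{t\ge0:\hat\gamma_\xi(t)\notin I^+(S_0)\}\in[0,\infty].
\]
If $c(\xi)<\infty$, then $\hat\gamma_\xi(c(\xi))$ is the \emph{null cut point} of $\xi$.
\end{defi}

By (C1), $\hat\gamma_\xi(t)\in I^+(S_0)$ if and only if $t>c(\xi)$.

If $S$ is a $C^1$ submanifold, we consider $c$ on the $(n-1)$-dimensional manifold
\[
\nu(S_0)=\{(s,[p]):s\in S,\ p|_{T_sS}=0\}.
\]
The map $[p]\mapsto(1,H_p)$ identifies it with the normalized lightlike orthogonal bundle of \cite{JPS}. Since $\partial J^+(S_0)=J^+(S_0)\setminus I^+(S_0)$, our $c$ agrees with the function defined there.

\begin{thm}\label{t:reach}
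For each $x_0\in N$ and each chart around it, there are a neighborhood $U$ of $x_0$ and $\varepsilon,C>0$, independent of the source, with the following property. For any closed $S$ and any $\xi=(s,[e])$ with $s\in S\cap U$ and $|e|=1$, put
\[
\rho(\xi)=\sup\{r\in[0,C\varepsilon]:B(s+re,r)\cap S=\emptyset\}.
\]
Then
\[
\rho(\xi)/C\le\min\{c(\xi),\varepsilon\}\le C\rho(\xi).
\]
\end{thm}

\begin{proof}
Apply Lem.~\ref{l:ell} at $(0,x_0)$. Choose $U$ and $\varepsilon<\sigma_0$ so that the balls above lie in the chart and $\hat\gamma_\xi([0,\varepsilon])\subset Q$. For $0<t<\varepsilon$, the inequality $t\le c(\xi)$ means that $O_t=\{\ell(\hat\gamma_\xi(t),\cdot)>0\}$ misses $S$. By parts (i), (ii) and (iv) of that lemma,
\[
B(s+te/C,\ t/C)\subset O_t\subset B(s+Cte,\ Ct).
\]
So $Ct<\rho(\xi)$ implies $t\le c(\xi)$, and the latter implies $t/C\le\rho(\xi)$.
\end{proof}

\begin{cor}\label{c:C11}
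For a properly embedded $C^1$ submanifold $S$, the function $c$ has locally a positive lower bound on $\nu(S_0)$ if and only if $S$ is $C^{1,1}$.
\end{cor}

\begin{proof}
The ball $B(s+re,r)$ misses $s'$ if and only if $2r\,e\cdot(s'-s)\le|s'-s|^2$. So, by Thm.~\ref{t:reach}, the lower bound is equivalent to the local validity of
\[
\operatorname{dist}(s'-s,T_sS)\le C|s'-s|^2,\qquad s,s'\in S,
\]
which is Federer's condition for positive reach \cite[Thm.~4.18]{Fe}. If $S$ is the graph of $f$, it reads $|f(y')-f(y)-Df(y)(y'-y)|\le C'|y'-y|^2$. This holds locally exactly when $Df$ is locally Lipschitz.
\end{proof}

\section{Regularity of the null cut function}\label{s:reg}

\subsection{Families of sources and their generators}
Parameters are included from the beginning, so that the vertex of a light cone may vary.

\begin{conv}\label{conv2}
Let $k\in\{2,3\}$ and $\alpha\in[0,1]$. The parameter $\lambda$ ranges over an open set $\Lambda$ of a Euclidean space, possibly a single point. The sources are
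\[
S^\lambda=\{t_\lambda\}\times j_\lambda(S).
\]
Here $t_\lambda$ is smooth in $\lambda$, each $j_\lambda:S\to N$ is an embedding of a manifold $S$ with $\dim S<n$, and $(\lambda,s)\mapsto(\lambda,j_\lambda(s))$ is a proper $C^{k,\alpha}$ map into $\Lambda\times N$.

The set $X=\bigcup_\lambda\{\lambda\}\times\nu(S^\lambda)$ is a $C^{k-1,\alpha}$ manifold, and $(\gamma_\xi(t),p_\xi(t))$ is $C^{k-1,\alpha}$ in $(t,\xi)\in\R\times X$. The function $c$ is defined on $X$ as before, with $t_\lambda$ in place of $0$. By Cor.~\ref{c:C11}, $c(\xi)>t_\lambda$. A family of functions is called bounded in $C^{0,0}$ if it is bounded and uniformly equicontinuous.
\end{conv}

\begin{lemma}\label{l:gen}
{\rm(i)} Each $q\in J^+(S^\lambda)\setminus I^+(S^\lambda)$ with $t(q)>t_\lambda$ lies on $\hat\gamma_\eta$ for some $\eta\in\nu(S^\lambda)$.

{\rm(ii)} Let $q_0=(T,x_0)\in J^+(S^{\lambda_0})\setminus I^+(S^{\lambda_0})$ and $t_{\lambda_0}<a<T$. The set
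\[
Z=\{\eta\in\nu(S^{\lambda_0}):\hat\gamma_\eta(T)=q_0\}
\]
is compact. If $V$ is a neighborhood of $Z$ in $X$, then, for $(\lambda,q)$ close to $(\lambda_0,q_0)$,
\[
q\in I^+(S^\lambda)\iff\ell(q,\gamma_\eta(a))>a\ \text{ for some }\eta\in V\cap\nu(S^\lambda).
\]
\end{lemma}

\begin{proof}
(i) By (C2), a ray $\hat\gamma$ joins some $(t_\lambda,s)\in S^\lambda$ to $q$. For small $\sigma>0$, the point $q'=\hat\gamma(t_\lambda+\sigma)$ is not in $I^+(S^\lambda)$. So $\ell(q',\cdot)\le t_\lambda$ on $j_\lambda(S)$, with equality at $s$. By Lem.~\ref{l:ell}(ii), the initial covector of $\hat\gamma$ is conormal.

(ii) By (C3) and properness, $Z$ is compact and $\{(\lambda,q):q\in J^+(S^\lambda)\}$ is closed. The implication $\Leftarrow$ follows from (C1).

For the converse, let $(\lambda_i,q_i)\to(\lambda_0,q_0)$ with $q_i=(t_i,x_i)\in I^+(S^{\lambda_i})$. Let $t_i'<t_i$ be the least time such that $q_i'=(t_i',x_i)\in J^+(S^{\lambda_i})$. Then $q_i'\notin I^+(S^{\lambda_i})$. Any accumulation point $t'\le T$ of the $t_i'$ satisfies $(t',x_0)\in J^+(S^{\lambda_0})$, and thus $t'=T$, because $q_0\notin I^+(S^{\lambda_0})$.

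By (i), $q_i'=\hat\gamma_{\eta_i}(t_i')$ with $\eta_i\in\nu(S^{\lambda_i})$, for large $i$. The $\eta_i$ remain in a compact subset of $X$ and accumulate only on $Z$. So, for large $i$, we have $\eta_i\in V$ and $\hat\gamma_{\eta_i}(a)\le q_i'\ll q_i$.
\end{proof}

\subsection{The two-point function}
A time $a>t_\lambda$ will be called \emph{regular} for $\xi\in\nu(S^\lambda)$ if $\nu(S^\lambda)\ni\eta\mapsto\gamma_\eta(a)$ is an immersion at $\xi$.

Fix $\xi_0\in\nu(S^{\lambda_0})$ and $T>t_{\lambda_0}$, and apply Lem.~\ref{l:ell} at $q_0=\hat\gamma_{\xi_0}(T)$. Suppose that
\begin{equation}\label{e:a}
\max\{t_{\lambda_0},T-\sigma_0\}<a<T
\end{equation}
and that $a$ is regular for $\xi_0$. By \eqref{e:cons},
\begin{equation}\label{e:gauss}
p_\eta(a)\cdot d\gamma_\eta(a)=0\qquad\text{along each }\nu(S^\lambda).
\end{equation}
Order the coordinates of $N$ so that the component $p_n$ of $p_{\xi_0}(a)$ is nonzero. Then $\lambda$ and the first $n-1$ coordinates $y$ of $\gamma_\eta(a)$ form a $C^{k-1,\alpha}$ chart of $X$ around $\xi_0$. After a translation, $\xi_0=(\lambda_0,0)$. In this \emph{graph chart},
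\[
\gamma_{(\lambda,y)}(a)=\phi(\lambda,y)=(y,f(\lambda,y)).
\]
By \eqref{e:gauss}, $\partial f/\partial y^i=-p_i/p_n$. So, not only $\phi$ but also $\partial_y\phi$ is $C^{k-1,\alpha}$ in $(\lambda,y)$. For $w\in\R^{n-1}\setminus\{0\}$, define
\[
\D(q,\lambda,y)=\ell(q,\phi(\lambda,y))-a,\qquad
E_w(t,\lambda,y)=\frac{\D\big(\hat\gamma_{(\lambda,y)}(t),\lambda,y+w\big)}{|w|^2}.
\]

\begin{lemma}\label{l:key}
There are $r,\kappa>0$ such that, on the set where $|t-T|$, $|\lambda-\lambda_0|$ and $|y|$ are less than $r$, the functions $E_w$ with $0<|w|<2r$ form a bounded family in $C^{k-2,\alpha}$ and satisfy $\partial_tE_w\ge\kappa$.
\end{lemma}

\begin{proof}
Put $q=\hat\gamma_{(\lambda,y)}(t)$. By Lem.~\ref{l:ell}(i), (ii) and \eqref{e:gauss},
\begin{equation}\label{e:van}
\D(q,\lambda,y)=0,\qquad(\partial_y\D)(q,\lambda,y)=0 .
\end{equation}
Taylor's formula gives
\begin{equation}\label{e:tay}
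E_w(t,\lambda,y)=\int_0^1(1-\theta)\,(\partial_y^2\D)(q,\lambda,y+\theta w)\Big(\frac w{|w|},\frac w{|w|}\Big)\,d\theta .
\end{equation}
Here $\partial_y^2\D=\partial_z^2\ell(\partial_y\phi,\partial_y\phi)+\partial_z\ell\cdot\partial_y^2\phi$ is $C^{k-2,\alpha}$ in all its arguments, and $q$ is a $C^{k-1,\alpha}$ function of $(t,\lambda,y)$. This proves the first assertion.

The unit covector of $\hat\gamma_{(\lambda,y)}$ at $q$ is $\omega(q,\phi(\lambda,y))$. So, by Lem.~\ref{l:ell}(iii),
\begin{equation}\label{e:mon}
|w|^2\,\partial_tE_w\ge\kappa\,\big|\omega(q,\phi(\lambda,y+w))-\omega(q,\phi(\lambda,y))\big|^2 .
\end{equation}
The map $y\mapsto(\ell,\omega)(q_0,\phi(\lambda_0,y))$ is an immersion by Lem.~\ref{l:ell}(i). The differential of its first component vanishes at $y=0$, by \eqref{e:van}. Therefore, its second component has injective differential at $y=0$. For small $r$, the differential of $y\mapsto\omega(q,\phi(\lambda,y))$ stays close to this fixed injective map. Hence the right-hand side of \eqref{e:mon} is at least $\kappa'|w|^2$, for some $\kappa'>0$.
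\end{proof}

The next fact is classical for smooth sources. The previous lemma yields it with two derivatives only.

\begin{lemma}\label{l:foc}
Every time in $(t_{\lambda_0},c(\xi_0))$ is regular for $\xi_0\in\nu(S^{\lambda_0})$.
\end{lemma}

\begin{proof}
Consider first the times $t_{\lambda_0}+\sigma$ with small $\sigma>0$. In a chart, represent conormal directions by unit covectors $p$. Let $(Y,P)$ be a unit tangent vector to $\nu(S^{\lambda_0})$ at $\xi_0$. Then $P\perp p$. Also $|P\cdot Y|\le C|Y|^2$, since $-P\cdot Y$ is the second fundamental form of the source in the direction $p$, evaluated on $(Y,Y)$. The corresponding variation of the position is
\[
Y(\sigma)=Y+\sigma(H_{px}Y+H_{pp}P)+O(\sigma^2),
\]
uniformly in $(Y,P)$. If $Y(\sigma)=0$, then $|Y|=O(\sigma)$ and $|P|=1+O(\sigma^2)$. Multiplying by $P$ gives $0=\sigma H_{pp}(P,P)+O(\sigma^2)$, which is impossible for small $\sigma$.

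Thus, if the lemma fails, there is a first non-regular time $T\in(t_{\lambda_0},c(\xi_0))$. Choose $a$ as in \eqref{e:a}. It is regular, so Lem.~\ref{l:key} applies. Fix $t\in(T,T+r)$ with $t<c(\xi_0)$. As $\hat\gamma_{\xi_0}(t)\notin I^+(S^{\lambda_0})$, we have $E_w(t,\xi_0)\le0$. Hence
\[
E_w(T,\xi_0)\le-\kappa(t-T)\qquad\text{for all }w .
\]
Letting $w\to0$ in \eqref{e:tay}, we see that $\partial_y^2\D(q_0,\lambda_0,0)$ is negative definite. On the other hand, differentiating the second identity in \eqref{e:van} at time $T$ gives
\[
\partial_y^2\D=-\partial_q\partial_y\D\circ\partial_y\hat\gamma_{(\lambda_0,y)}(T)\qquad\text{at }y=0 .
\]
So $\partial_y\hat\gamma_{(\lambda_0,y)}(T)$ is injective at $y=0$, and $T$ is regular, a contradiction.
\end{proof}

\subsection{H\"older continuity and semiconcavity}
A locally Lipschitz function $c$ is \emph{locally $\alpha$-semiconcave} if, in small coordinate balls,
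\[
(1-\theta)c(\xi_1)+\theta c(\xi_2)-c\big((1-\theta)\xi_1+\theta\xi_2\big)\le C\theta(1-\theta)|\xi_2-\xi_1|^{1+\alpha}
\]
for all $\theta\in[0,1]$. The notion is invariant under $C^2$ changes of chart. For $\alpha=1$ we simply say \emph{locally semiconcave}; such a function is locally the sum of a concave function and a smooth one.

\begin{thm}\label{t:main}
Under Conv.~\ref{conv2}, the null cut function $c:X\to\R\cup\{\infty\}$ is continuous. Moreover, on the open set $\{c<\infty\}$ and for $0<\alpha\le1$:
\begin{itemize}
\item[(i)] if the sources are $C^{2,\alpha}$, then $c$ is locally $C^{0,\alpha}$;
\item[(ii)] if the sources are $C^{3,\alpha}$, then $c$ is locally Lipschitz and locally $\alpha$-semiconcave.
\end{itemize}
In particular, $c$ is locally Lipschitz for $C^{2,1}$ sources and locally semiconcave for $C^{3,1}$ sources.
\end{thm}

\begin{proof}
Fix $\xi_0\in\nu(S^{\lambda_0})$ and a finite $T\in(t_{\lambda_0},c(\xi_0)]$. Put $q_0=\hat\gamma_{\xi_0}(T)$ and take $a$ as in \eqref{e:a}. By Lem.~\ref{l:foc}, $a$ is regular for $\xi_0$. Let $Z$ be as in Lem.~\ref{l:gen}.

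\smallskip
\emph{Step 1: the competitors.} Lem.~\ref{l:key} provides the functions $E_w$ and a neighborhood $V_0=\{|\lambda-\lambda_0|<r,\ |y|<r\}$ of $\xi_0$. Around each $\eta\in Z\setminus V_0$, take a chart $(\lambda,y')$ of $X$ and put
\[
E'_{y'}(t,\xi)=\ell\big(\hat\gamma_\xi(t),\gamma_{(\lambda,y')}(a)\big)-a,\qquad\xi\in\nu(S^\lambda).
\]
This is $C^{k-1,\alpha}$ in $(t,\xi,y')$ near $(T,\xi_0,\eta)$. The rays of $\xi_0$ and $\eta$ are different and pass through $q_0$, so their unit covectors at $q_0$ differ. By Lem.~\ref{l:ell}(iii), $\partial_tE'_{y'}$ has a positive lower bound near $(T,\xi_0,\eta)$.

Cover the compact set $Z\setminus V_0$ by finitely many small product neighborhoods $V_1,\dots,V_l$ of this type. Collect all the $E_w$ and all the $E'_{y'}$ in one family. On a small box $I\times B$ around $(T,\xi_0)$, this family is bounded in $C^{k-2,\alpha}$, and its $t$-derivatives are at least some $\kappa>0$. So, its supremum $G$ is continuous and
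\begin{equation}\label{e:G}
G(t',\xi)-G(t,\xi)\ge\kappa(t'-t)\qquad\text{for }t'\ge t .
\end{equation}
After reducing the box, we claim that
\begin{equation}\label{e:equiv}
G(t,\xi)>0\iff t>c(\xi).
\end{equation}
If a member of the family is positive, then $\hat\gamma_\xi(t)\in I^+(S^\lambda)$ by (C1). Conversely, let $t>c(\xi)$. Lem.~\ref{l:gen}(ii), with $V=V_0\cup\dots\cup V_l$, gives $\eta\in V\cap\nu(S^\lambda)$ such that $\ell(\hat\gamma_\xi(t),\gamma_\eta(a))>a$. If $\eta\in V_i$ with $i\ge1$, some $E'_{y'}$ is positive. If $\eta\in V_0$, then $\eta\ne\xi$ by \eqref{e:van}. So $\eta=(\lambda,y+w)$ with $0<|w|<2r$, and $E_w$ is positive.

\smallskip
\emph{Step 2: continuity.} The openness of $\ll$ makes $c$ upper semicontinuous. If $T<c(\xi_0)$, then \eqref{e:G} and \eqref{e:equiv} give $G(T,\xi_0)<0$. Hence $G(T,\xi)<0$, and so $c(\xi)\ge T$, for $\xi$ near $\xi_0$. As $T$ is arbitrary, $c$ is lower semicontinuous.

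\smallskip
\emph{Step 3: the estimates.} Let now $T=c(\xi_0)<\infty$, and reduce the convex set $B$ so that $c(B)\subset I$. By \eqref{e:equiv} and continuity, $G(c(\xi),\xi)=0$. So, by \eqref{e:G},
\[
\kappa\,|c(\xi_1)-c(\xi_2)|\le|G(c(\xi_1),\xi_2)|=|G(c(\xi_1),\xi_2)-G(c(\xi_1),\xi_1)| .
\]
The last term is at most $C|\xi_2-\xi_1|^\alpha$ if $k=2$, and at most $C|\xi_2-\xi_1|$ if $k=3$. This proves (i) and the first part of (ii).

For $k=3$, put $P_i=(c(\xi_i),\xi_i)$ and $(t_\theta,\xi_\theta)=(1-\theta)P_1+\theta P_2$. Every member $E$ of the family satisfies $E(P_i)\le0$. So, the uniform $C^{1,\alpha}$ bound gives
\[
E(t_\theta,\xi_\theta)\le C\theta(1-\theta)|P_2-P_1|^{1+\alpha}\le C'\theta(1-\theta)|\xi_2-\xi_1|^{1+\alpha}.
\]
The same bound holds then for $G(t_\theta,\xi_\theta)$. If $t_\theta>c(\xi_\theta)$, then \eqref{e:G} gives $\kappa(t_\theta-c(\xi_\theta))\le G(t_\theta,\xi_\theta)$, which is the required inequality. Otherwise that inequality is trivial.
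\end{proof}

\subsection{Optimality}\label{s:opt}
The theorem is sharp already for waves of unit speed in the Euclidean plane. First, $c$ need not be differentiable for smooth sources. If $S=\{(0,0),(2,0),(0,2)\}$, the ray which leaves the origin at an angle $\vartheta\in(0,\pi/2)$ has $c=\min\{1/\cos\vartheta,1/\sin\vartheta\}$. Second, no exponent can be increased (compare \cite[App.~A]{LN} for the failure of Lipschitz continuity).

\begin{prop}
Let $0<\alpha<1$. There is a closed convex $C^{2,\alpha}$ curve for which $c$ is not locally $C^{0,\alpha'}$ for any $\alpha'>\alpha$. There is also a closed convex $C^{3,\alpha}$ curve for which $c$ is not locally $\alpha'$-semiconcave for any $\alpha'>\alpha$.
\end{prop}

\begin{proof}
Put $\beta=k-2+\alpha$. Let $R(\vartheta)$ be even, $\pi$-periodic, smooth outside $\pi\mathbb Z$, strictly increasing on $[0,\pi/2]$, and equal to $1+|\vartheta|^\beta$ near $0$. The curve
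\[
P(\vartheta)=\int_0^\vartheta R(\theta)(-\sin\theta,\cos\theta)\,d\theta
\]
is closed, convex and of class $C^{k,\alpha}$ in arclength. It has a horizontal and a vertical axis of symmetry, and $\vartheta$ is a $C^{k-1,\alpha}$ coordinate on its inner normal bundle.

For $0<\vartheta<\pi$, the inner normal at $P(\vartheta)$ meets the horizontal axis at a point $(A(\vartheta),0)$, after a distance
\[
\tau(\vartheta)=\frac1{\sin\vartheta}\int_0^\vartheta R(\theta)\cos\theta\,d\theta .
\]
On $(0,\pi/2]$, $\tau(\vartheta)$ is a weighted average of $R$ on $(0,\vartheta)$. So $\tau<R$ and $A'=-(R-\tau)/\sin\vartheta<0$ there. By symmetry, $A$ is strictly decreasing on $(0,\pi)$. Moreover,
\[
\frac{d}{d\theta}\,\frac12\big|P(\theta)-(A(\vartheta),0)\big|^2=R(\theta)\sin\theta\,\big(A(\vartheta)-A(\theta)\big),\qquad0<\theta<\pi .
\]
Thus, the points of the curve closest to $(A(\vartheta),0)$ are exactly $P(\pm\vartheta)$, and $c(\pm\vartheta)=\tau(\vartheta)$. By continuity, $c(0)=1$, and
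\[
c(\vartheta)=1+\frac{|\vartheta|^\beta}{1+\beta}\,(1+o(1))\qquad\text{as }\vartheta\to0 .
\]
For $k=2$ this excludes any greater H\"older exponent. For $k=3$, consider $c(\vartheta)+c(-\vartheta)-2c(0)$, which has exact order $|\vartheta|^{1+\alpha}$.
\end{proof}

\section{The cut locus and the arrival time}\label{s:app}

\subsection{Size of the null cut locus}
Let $\mathcal H^{n-1}$ be the Hausdorff measure for any auxiliary Riemannian metric. The \emph{null cut locus} is the set of null cut points of $\nu(S_0)$.

\begin{cor}\label{c:size}
If $S$ is a properly embedded $C^{2,1}$ submanifold, its null cut locus is closed, $(n-1)$-rectifiable and has locally finite $\mathcal H^{n-1}$ measure.
\end{cor}

\begin{proof}
Let $K\subset M$ be compact. By (C3) and the continuity of $c$, the $\xi$ whose null cut point lies in $K$ form a compact subset of $\{c<\infty\}$. By Thm.~\ref{t:main}, the map $\xi\mapsto\hat\gamma_\xi(c(\xi))$ is locally Lipschitz on this $(n-1)$-dimensional manifold.
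\end{proof}

For a wildfire with a compact $C^{2,1}$ initial front ($n=2$), the set where the front runs into itself before any given time thus has finite length.

\subsection{Arrival time and PDE's}
In this subsection, $\partial_t$ is the given field of observers, and it is assumed to be timelike. The \emph{arrival time} is
\[
u(x)=\inf\{t:(t,x)\in J^+(S_0)\}\in[0,\infty].
\]
It is continuous, by (C1) and (C3).

\begin{cor}\label{c:arr}
Let $S$ be a properly embedded $C^{2,1}$ submanifold. On $\Omega=\{0<u<\infty\}$, $u$ is a viscosity solution of $H(u,x,du)=1$. It is $C^{2,1}$ outside a relatively closed subset of $\Omega$ with locally finite $\mathcal H^{n-1}$ measure.
\end{cor}

\begin{proof}
Let $x\in\Omega$ and $t=u(x)$. By Lem.~\ref{l:gen}(i), $x=\gamma_\xi(t)$ with $t\le c(\xi)$.

Suppose that a $C^1$ function $\varphi$ touches $u$ from below at $x$. Since $u(\gamma_\xi(t-h))=t-h$, we get $d\varphi(\dot\gamma_\xi(t))\ge1$, and so $H(t,x,d\varphi)\ge1$. Suppose that $\varphi$ touches from above, and let $v$ lie inside $\Sigma_{(t,x)}$. In a chart, $u(x)\le u(x-hv)+h$ for small $h>0$. So $d\varphi(v)\le1$, and $H(t,x,d\varphi)\le1$.

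If $t<c(\xi)$, the map $(t,\xi)\mapsto\gamma_\xi(t)$ is a local $C^{1,1}$ diffeomorphism. This follows from Lem.~\ref{l:foc}, \eqref{e:gauss} and $p(\dot\gamma)=H>0$. As $c$ is continuous, $u(\gamma_\xi(t))=t$ nearby. Therefore $du=p_\xi(t)/H$ is $C^{1,1}$ near $x$. The remaining points are projections of null cut points. These lie on the graph of $u$, and Cor.~\ref{c:size} applies.
\end{proof}

Li and Nirenberg \cite[\S1.4]{LN} consider equations $\Phi(u,du)=1$, where $V=\{\Phi<1\}\subset\R\times\R^n$ is convex. They obtain a solution whose singular set has finite measure when the highest point of $\overline V$ is off the first axis \cite[Prop.~1.4]{LN}. They expect the same in the remaining case, to which their method does not apply. We settle that case.

\begin{cor}\label{c:LN}
Let $V\subset\R\times\R^n$ be an open convex set containing the origin, with bounded horizontal slices and a smooth boundary of positive principal curvatures. Assume that the first coordinate attains its maximum on $\overline V$ at $(\bar t,0)$. Let $\Phi$ be continuous, with $\Phi<1$ on $V$ and $\Phi>1$ outside $\overline V$.

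Then, on any bounded $C^{2,1}$ domain $D\subset\R^n$, the problem $\Phi(U,dU)=1$, $U|_{\partial D}=0$ has a positive viscosity solution which is locally $C^{1,1}$ outside a closed set of finite $\mathcal H^{n-1}$ measure.
\end{cor}

\begin{proof}
Put $b=\sqrt{\bar t}$ and, for $0\le t<b$,
\[
K_t=\big\{p:\big(\bar t-(b-t)^2,\ 2(b-t)p\big)\in V\big\}.
\]
These are bounded, strongly convex domains containing $0$. Near its top, $\partial V$ is the graph of $\bar t-\psi(p)$, where $\psi$ has a non-degenerate zero minimum at $0$. So, for small $\sigma=b-t$, the set $K_t$ is given by $\psi(2\sigma p)/\sigma^2<1$. This function is smooth across $\sigma=0$, where it is a positive definite quadratic form. Hence $K_t$ extends to a smooth family of such domains for all $t\in\R$, constant for large $|t|$.

Let $\Sigma_{(t,x)}$ be the boundary of the polar body of $K_t$, so that $K_t=\{H(t,\cdot)<1\}$. The speeds are bounded above and below. So, the slices are Cauchy and the arrival time $u$ from $S=\partial D$ is Lipschitz. Define
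\[
U=\bar t-\max\{b-u,0\}^2 .
\]
It is positive on $D$ and vanishes on $\partial D$. Where $u<b$, $U$ is a viscosity solution by Cor.~\ref{c:arr} and a smooth increasing change of the unknown. At the points where $u\ge b$, $U$ is differentiable with $(U,dU)=(\bar t,0)\in\partial V$, so the equation holds too. Finally, $U$ is locally $C^{1,1}$ outside the projection of the null cut locus. The part of this locus over $\overline D$ is compact, and so it has finite measure by Cor.~\ref{c:size}.
\end{proof}

\subsection{The time-independent case}
Let $\Sigma$ be the indicatrix of a smooth Finsler metric on $N$ which is forward and backward complete. The slices are Cauchy, and $(0,s)\ll(t,x)$ means $d(s,x)<t$. So, $c$ is the usual cut time.

\begin{cor}\label{c:riem}
In a complete Riemannian or Finsler manifold, the cut time is locally semiconcave on the open subset of the unit tangent bundle where it is finite. The same holds on the unit normal bundle of any properly embedded $C^{3,1}$ submanifold. Each injectivity domain is locally semiconvex: around each boundary point, it is convex in a suitable smooth chart.
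\end{cor}

\begin{proof}
Apply Thm.~\ref{t:main}, first to the family of all one-point sources and then to the submanifold. In local polar coordinates $(r,y)$, an injectivity domain is $\{r<c(y)\}$. If $c(y)-C|y|^2$ is concave, this set is convex in the coordinates $(r-C|y|^2,y)$.
\end{proof}

\section{The case of Lorentzian causal geodesics}\label{s:lor}

Let $(M,g)$ be a smooth globally hyperbolic spacetime of signature $(+,-,\dots,-)$, with time separation $d$. The nonzero future-directed causal vectors form a manifold with boundary $\mathcal A\subset TM$. For $v\in\mathcal A$ with base point $\lambda$, put $|v|=\sqrt{g(v,v)}$. The \emph{cut time} is
\[
\varrho(v)=\sup\{\tau\ge0:d(\lambda,\exp(\tau v))=\tau|v|\}.
\]
Let $\mathcal A_*$ be the set of $v\in\mathcal A$ such that $\varrho(v)<\infty$ and the cut point $\exp(\varrho(v)v)$ exists.

Causal geodesics of $M$ lift to lightlike ones of $M\times\R$. The lift involves $|v|$, which is not Lipschitz at the light cone. So, Thm.~\ref{t:main} alone would only give the H\"older exponent $1/2$ there. The reflection of the extra factor removes this loss.

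\begin{thm}\label{t:lor}
The set $\mathcal A_*$ is open in $\mathcal A$, and $\varrho$ is locally Lipschitz and locally semiconcave on $\mathcal A_*$. This holds jointly in the base point and the vector, and up to the lightlike boundary (in half-space charts).
\end{thm}

\begin{proof}
\emph{Step 1: the lift.} By \cite{BS}, $M=\R\times N$, where $t$ is a Cauchy temporal function and $\partial_t$ is timelike. Endow $\tilde M=M\times\R$ with the metric $g-d\zeta^2$. A causal curve of $\tilde M$ projects onto a causal curve of $M$, and $|\dot\zeta|$ is bounded by the Lorentzian speed of the projection. So, the slices of $t$ are Cauchy in $\tilde M$. Moreover,
\[
(\lambda,0)\ll(q,\zeta)\iff|\zeta|<d(\lambda,q).
\]

Take as sources the points $(\lambda,0)$, $\lambda\in M$. Their rays are the curves $\tau\mapsto(\exp(\tau v),\tau m)$, with $v\in\mathcal A$, $dt(v)=1$ and $m^2=g(v,v)$. The equivalence above shows that $c(v,m)<\infty$ exactly when $v\in\mathcal A_*$, and then $c(v,m)=t(\exp(\varrho(v)v))$. In particular, $\mathcal A_*$ is open.

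The affine parameter is a smooth function of $(t,v)$, increasing in $t$, and $\varrho$ is homogeneous of degree $-1$. So, it suffices to prove the estimates for $v\mapsto c(v,|v|)$ on $\{dt(v)=1\}$. Near timelike vectors, they follow from Thm.~\ref{t:main}.

Near a lightlike $v_0\in\mathcal A_*$, take coordinates $(b,\mu)$ on $\mathcal A\cap\{dt(v)=1\}$ with $\mu=g(v,v)\ge0$. Then $(b,m)$, with $m^2=\mu$, are coordinates on $X$. The reflection $\zeta\mapsto-\zeta$ acts on them by $m\mapsto-m$. We will rebuild the family in the proof of Thm.~\ref{t:main} so that all its members are even in $m$.

\smallskip
\emph{Step 2: elimination of the extra variable.} Put $\xi_0=(v_0,0)$ and $T=c(\xi_0)$, and take $q_0$, $a$, $Z$ as in that proof, using a product chart of $N\times\R$. As $\zeta(q_0)=0$, every $\eta\in Z$ has $m=0$. Also $c(\eta)\ge T$, so $a$ is regular for $\eta$.

The covector of $\eta$ has no $d\zeta$ component. Hence the graph chart around $\eta$ can be taken as $(\lambda,y,\zeta)$, with $y\in\R^{n-1}$ and
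\[
\phi(\lambda,y,\zeta)=(y,f(\lambda,y,\zeta),\zeta),
\]
where $f$ is even in $\zeta$. Write the points of $\tilde M$ as $\tilde q=(q,\zeta')$. The smooth function $\D(\tilde q,\lambda,y,\zeta)$ is invariant under $(\zeta',\zeta)\mapsto(-\zeta',-\zeta)$.

We claim that $\partial_\zeta^2\D<0$ at $(q_0,\eta)$. Let $\tau(t)$ be the affine parameter of a ray at time $t$. The $M$-component of $\hat\gamma_{(\lambda,y,\zeta)}(T)$ is even in $\zeta$, and its last component is $\zeta\,\tau(T)/\tau(a)$. So, differentiating \eqref{e:van} in $\zeta$ at $\zeta=0$,
\[
\partial_\zeta^2\D=-\frac{\tau(T)}{\tau(a)}\,\partial_{\zeta'}\partial_\zeta\D=\frac{\tau(T)}{\tau(a)}\,\partial_\zeta^2\ell .
\]
The last equality holds because $\partial_\zeta f=0$ there and $\ell$ depends on $\zeta',\zeta$ only through $\zeta'-\zeta$. Now, $\partial_\zeta$ is tangent to the boundary of $\{\ell(q_0,\cdot)>a\}$, so $\partial_\zeta^2\ell<0$ by Lem.~\ref{l:ell}(iv). This proves the claim.

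Consequently, for $(\tilde q,\lambda,y)$ near its base value, $\zeta\mapsto\D$ has a unique critical point $\zeta^*$ in a fixed small interval around $0$. It is the maximum on that interval, and it depends smoothly on $(\tilde q,\lambda,y)$. The maximum value
\[
\D^*(\tilde q,\lambda,y)=\D(\tilde q,\lambda,y,\zeta^*)
\]
is smooth and even in $\zeta'$. Its first derivatives are those of $\D$ at $\zeta^*$.

\smallskip
\emph{Step 3: the even family.} For $\xi=(\lambda,y,\zeta)$ near $\xi_0$, replace $E_w$ and $E'_{y'}$, respectively, by
\[
|w|^{-2}\,\D^*(\hat\gamma_\xi(t),\lambda,y+w)\quad(w\in\R^{n-1}\setminus\{0\}),\qquad\D^*(\hat\gamma_\xi(t),\lambda,y').
\]
The first expression uses the chart around $\xi_0$. The second one uses the finitely many charts which cover the rest of $Z$.

For $w=0$, \eqref{e:van} gives $\zeta^*=\zeta$, and $\D^*$ and $\partial_y\D^*$ vanish. So, Taylor's formula \eqref{e:tay} bounds the derivatives of each order of the first functions, uniformly in $w$. By the proof of Lem.~\ref{l:key}, applied to the displacement $(w,\zeta^*-\zeta)$, their $t$-derivatives are at least
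\[
\kappa\,|w|^{-2}\big(|w|^2+|\zeta^*-\zeta|^2\big)\ge\kappa .
\]
The second functions are handled as before.

The equivalence \eqref{e:equiv} persists. Indeed, $\D^*\ge\D$, and each value of $\D^*$ is a value of $\D$. Also, a positive value in the chart around $\xi_0$ requires $w\ne0$.

All the members $E$ of the new family are even in $m$, and their derivatives of each order in $(t,b,m)$ are uniformly bounded. Regarded as functions of $\mu=m^2\ge0$, they satisfy
\[
\partial_\mu E=\frac{\partial_mE}{2m}=\frac12\int_0^1(\partial_m^2E)(t,b,\theta m)\,d\theta ,
\]
which is again even in $m$ with uniformly bounded derivatives. Applying this identity twice, the family is bounded in $C^2$ in the variables $(t,b,\mu)$, up to $\mu=0$. Step~3 of the proof of Thm.~\ref{t:main} only requires $B$ to be convex. Applied to a half-ball in $\{\mu\ge0\}$, it shows that $c$ is Lipschitz and semiconcave in $(b,\mu)$.
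\end{proof}

\end{document}
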